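# Hodge, twistor and motivic structures on the relative Malcev homotopy type of an arbitrary variety

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hain put a mixed Hodge structure on the completion of the fundamental group of a smooth variety relative to a variation of Hodge structure. We extend this to the whole relative Malcev homotopy type of every connected algebraic variety, with no condition on the singularities and no unitarity condition on the monodromy at infinity. The same construction gives Nori motives. It also gives a mixed twistor structure on the full schematic homotopy type of every normal variety. We prove sharp weight bounds. As a consequence, the $GL_r$-representation scheme of a normal variety is cut out, at every semisimple point, by weighted homogeneous equations of degree at most $2r+2$.

## 1. Introduction

### 1.1. Previous results

Let $V$ be a polarized variation of Hodge structure on a smooth complex variety $X$, with monodromy $\rho$ Zariski dense in the automorphism group of the polarization. Hain [H98, Theorem 13.1] proved that the completion of $\pi_1(X,x)$ relative to $\rho$ carries a real mixed Hodge structure. For trivial $\rho$, the whole rational homotopy type had been treated by Morgan [Mor], Hain [H87] and Navarro Aznar [NA]. The best later results known to me are the following.

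* **Fundamental groups of smooth varieties.** Jacobsen [J], extending D'Addezio–Esnault [DE], allows any admissible variation. For motivic local systems he shows that the relative completion is a Nori motive. See also [H15, H16].
* **Higher homotopy.** Katzarkov, Pantev and Toën [KPT] treat smooth projective varieties. Pridham [P16] constructs real mixed Hodge and mixed twistor structures on relative Malcev homotopy types of compact Kähler manifolds and of possibly singular quasi-projective varieties. He requires *unitary monodromy around the boundary*, and leaves general local monodromy open [P16, §12]. This excludes, for example, the standard variation on a modular variety.
* **Deformation rings.** These are quadratic at semisimple representations for smooth projective $X$ [GM, Si]. For smooth $X$ and $\rho$ of finite image, Kapovich and Millson [KM] obtain generators of weights $1,2$ and relations of weights $2,3,4$. For smooth $X$ and variations with unipotent local monodromy, Lefèvre [L] constructs multiplicative mixed Hodge complexes and weighted homogeneous presentations. Bakker, Brunebarbe and Tsimerman [BBT] put mixed Hodge and mixed twistor structures on deformation rings for arbitrary $X$.

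### 1.2. Setting

We work in any of three theories. Each has a base field $F$, a coefficient field $k$, and a category $\mathsf M(U)$ for every smooth quasi-projective $U$.

| | $F$ | $k$ | $\mathsf M(U)$ |
|---|---|---|---|
| (H) | $\mathbb C$ | a subfield of $\mathbb R$ | admissible graded-polarizable variations of mixed Hodge structure |
| (N) | an algebraically closed subfield of $\mathbb C$ | $\mathbb Q$ | Nori motivic local systems |
| (T) | $\mathbb C$ | $\mathbb C$ | admissible graded-polarizable tame purely imaginary variations of mixed twistor structure |

Put $\mathsf T=\mathsf M(\mathrm{pt})$. This is the category of graded-polarizable mixed Hodge structures, of Nori motives, or of mixed twistor structures.

A *variety* is a separated scheme of finite type over $F$. Points are $F$-points unless stated otherwise, and topological notions refer to $X(\mathbb C)$. In §2 we define $\mathsf M(X)$ for every variety by testing on smooth ones. The local system underlying $V$ is written $|V|$.

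Let $X$ be connected and let $\mathfrak V$ be a set of objects of $\mathsf M(X)$. Let $\mathcal R$ be the Tannakian category generated by the semisimplifications of the $|V|$ for $V\in\mathfrak V$. Write $R_x$ for its pro-reductive group and $R_{x,y}$ for its path torsors. The local systems whose simple constituents lie in $\mathcal R$ have Tannaka group $\mathcal G_x$, the *relative completion*, and path torsors $\mathcal G_{x,y}$.

Let $S(X,\mathbb V)$ be the global sections of the cosimplicial Godement resolution of $\mathbb V$. On unions of local systems of finite rank, this functor and its variants below are extended by colimits. Let $\mathcal P^x$ be the local system $y\mapsto\mathcal O(R_{x,y})$.

The *relative Malcev homotopy type* is the $R_x$-equivariant cosimplicial commutative algebra $S_x=S(X,\mathcal P^x)$ with its augmentation to $\mathcal O(R_x)$, taken up to quasi-isomorphism. When $\mathcal R$ contains all semisimple local systems, this is the schematic homotopy type. Its homotopy groups are given by the bar construction [H98, P08, P16]:

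$$\mathcal O(\mathcal G_{x,y})=H^0B\big(k,S_x,\mathcal O(R_{x,y})\big),\qquad \varpi_n(X,y)^\vee=\big(QH^*B(k,S_y,k)\big)^{n-1}\quad(n\ge2).\tag{1}$$

Here $Q$ denotes indecomposables. As $y$ varies, both spaces form unions of local systems of finite rank with constituents in $\mathcal R$.

### 1.3. Results

**Theorem A.** *In each of the three theories, let $X$ be any connected variety and $\mathfrak V$ any set of objects of $\mathsf M(X)$.*

1. *$\mathcal O(R_x)$ is a Hopf algebra in $\operatorname{Ind}\mathsf T$. The relative Malcev homotopy type is represented by a cosimplicial commutative algebra $A_x$ in $\operatorname{Ind}\mathsf T$ whose coaction and augmentation are morphisms. It is functorial for pointed maps $g:Y\to X$ with $g^*\mathcal R_X\subset\mathcal R_Y$.*
2. *The rings $\mathcal O(\mathcal G_{x,y})$ form an object of $\operatorname{Ind}\mathsf M(X\times X)$ in exactly one way for which the counits are morphisms. Products, coproducts and antipodes are then morphisms. The structure on $\mathcal O(\mathcal G_x)$ is the one induced by $A_x$.*
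3. *The functor $V\mapsto V_x$ is an equivalence from the objects of $\mathsf M(X)$ with constituents in $\mathcal R$ to the $\mathcal O(\mathcal G_x)$-comodules in $\mathsf T$.*
4. *For $n\ge2$, the groups $\varpi_n(X,y)$, with the structures induced by the $A_y$, form a pro-object of $\mathsf M(X)$. Whitehead products, Hurewicz maps and the action of $\mathcal G_y$ are morphisms.*
5. *In (T), every semisimple local system on a normal variety underlies an object of $\mathsf M(X)$ that is pure of weight $0$. Hence the full schematic homotopy type of every connected normal variety carries a mixed twistor structure.*

The construction makes $H^n(X,|V|)$ an object $H^n(X,V)$ of $\mathsf T$. For smooth quasi-projective $X$ it is the usual one (Proposition 7).

For a local system $V$, let $m(V)$ be the least $m\ge0$ with the following property: on every smooth curve mapping to $X$, the local monodromies of $V$ at the punctures have Jordan blocks of size at most $m+1$. Thus $m(V)<\operatorname{rank}V$ for $V\neq0$. We call an object of $\mathsf M(X)$ *pure of weight $w$* if all its stalks are.

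**Theorem B.** *Work in (H) or (T).*

1. *Let $V\in\mathsf M(X)$ be pure of weight $0$. Then $H^n(X,V)$ has weights $\le 2n+m(V)$, and weights $\le n$ if $X$ is proper. It has weights $\ge n$ if $X$ is smooth, or if $X$ is normal and $n=1$.*
2. *Suppose the members of $\mathfrak V$ are pure. If $X$ is normal, then $\mathcal O(\mathcal G_x)$ has weights $\ge0$ and $W_0\mathcal O(\mathcal G_x)=\mathcal O(R_x)$. If $X$ is smooth, then $\varpi_n(X,x)$ has weights $\le-n$.*

The twistor case has purely topological consequences.

**Corollary C.** *Let $X$ be a connected normal complex variety. Let $\rho:\pi_1(X,x)\to R(\mathbb C)$ be any Zariski dense homomorphism to a reductive group. Below, $V$ runs over the irreducible representations of $R$.*

1. *The Lie algebra $\mathfrak u$ of the pro-unipotent radical of the relative completion has an $R$-equivariant graded presentation. Its generators of type $V$ have degrees in $[1,m(V)+2]$, and its relations of type $V$ have degrees in $[2,m(V)+4]$.*
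2. *Let $R\subset G$ with $G$ linear algebraic, and put $m=m(\mathfrak g)$, where $\mathfrak g=\operatorname{Lie}G$. The completed local ring of $\operatorname{Hom}(\pi_1(X,x),G)$ at $\rho$ is $\mathbb C[[t_1,\dots,t_a]]/(f_1,\dots,f_b)$. The $t_i$ have weights in $[1,m+2]$, and the $f_j\in(t_1,\dots,t_a)^2$ are weighted homogeneous of degree at most $m+4$. For $G=GL_r$ the degrees are at most $2r+2$.*
3. *If $X$ is smooth, the cochain algebra of $S_x$ has an $R$-equivariant minimal $A_\infty$-model on $\bigoplus_V H^*(X,V)\otimes V_x^*$ with the following property. The component of the operation $\mu_s$ with values in $H^n(X,V)\otimes V_x^*$ vanishes for $s>n+2+m(V)$.*

Part 1 extends Hain's quadratic presentation theorem [H98, §13] to open and normal varieties and to all reductive $\rho$. Part 2 extends the Kapovich–Millson theorem, in which $m=0$, from finite image to all semisimple representations. For example, $\mathbb C[[t_0,\dots,t_a]]/(t_0^n)$ with $n>2r+2$ never occurs at a semisimple representation of rank $r$.

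**What is new.** Theorem A removes Pridham's unitarity hypothesis in both the Hodge and twistor settings. It also provides rational and motivic structures on all the homotopy groups, and admissibility in the base point. Parts 2 and 3 were essentially known for smooth $X$ in (H) and (N). The bounds of Corollary C for general $\rho$ are also new, as far as I know.

The method is algebraic, so it does not cover the non-algebraic Kähler manifolds allowed in [H98, P16]. Our twistor structures are complex rather than real. We do not compare our structures on higher homotopy groups with earlier ones.

**Method.** On an Artin neighbourhood, cohomology can be computed inside the Tannakian category $\mathsf M(U)$, where multiplicative resolutions are easy to construct. We take the limit over all Artin neighbourhoods mapping to $X$. A finiteness argument shows that this infinite limit commutes with forgetting the extra structure.

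The use of Artin neighbourhoods to kill cohomology goes back to [SGA4, XI] and Beilinson [Be]; see also [KPT] and [U]. In (H) and (N), a homotopy-coherent version of our cochain functor could also be extracted from [Tu].

## 2. Variations

### 2.1. The results we quote

For each smooth quasi-projective $Y$ there is an abelian category $\mathsf P(Y)$ with an exact faithful realization functor to perverse sheaves. In the three theories its objects are:

* mixed Hodge modules [Sai];
* perverse Nori motives [IM, Te, J];
* algebraic tame purely imaginary mixed twistor $\mathcal D$-modules, realized at $\lambda=1$ [Sab, Mo07, Mo15], [BBT, §4].

Write $p$ for any map to the point. We use the following facts from these sources.

**(P1)** The categories $D^b\mathsf P(Y)$ have functors $f^*\dashv f_*$ and $f_!$ lifting those on constructible complexes. They have the usual composition isomorphisms and localization triangles, and $f_!=f_*$ for projective $f$.

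**(P2)** For connected $U$, $\mathsf M(U)$ is the full subcategory of $D^b\mathsf P(U)$ of objects whose realization is a local system in degree $0$. It is Tannakian. Realization and pull-back are exact tensor functors.

**(P3)** Objects of $\mathsf M(U)$ have a finite weight filtration whose graded pieces have semisimple underlying local systems. In (H) and (T) it is strict for morphisms and compatible with $\otimes$ and pull-back. In these two theories, if $V$ has weights $\ge w$ then $H^ap_*V$ has weights $\ge w+a$, and if $V$ has weights $\le w$ then $H^ap_!V$ has weights $\le w+a$.

**(P4)** In (H) and (T), let $V$ be pure of weight $0$ on a smooth curve. Let $j$ be the inclusion into the completion and $i$ a puncture. Then $H^1(i^*j_*V)$ is the cokernel of $N:\psi\to\psi(-1)$ on the unipotent nearby cycles. The weight filtration of $\psi$ is the monodromy filtration centred at $0$. In particular, $H^1(i^*j_*V)$ has weights $\le m+2$ if $N^{m+1}=0$.

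**(P5)** In (T), every semisimple local system on $U$ underlies a pure object of weight $0$. The pure objects of weight $0$ in $\mathsf T$ are direct sums of the unit.

Write $\mathsf T=\operatorname{Rep}\Theta$, with fibre functor $\omega$.

### 2.2. Smooth varieties

Let $U$ be connected, smooth and quasi-projective, and let $u\in U$. The functors $p^*$ and $u^*$ split the Tannaka group of $\mathsf M(U)$ as $\widetilde G_U=K_U\rtimes\Theta$. In (H) and (N) the next lemma is due to [DE, J]. We give a proof valid in all three theories.

**Lemma 1.**

(a) *The image of $\pi_1(U,u)$ is Zariski dense in $K_U$.*

(b) *Each $V\in\mathsf M(U)$ embeds in some $V'\in\mathsf M(U)$ such that $H^1(U,|V|)\to H^1(U,|V'|)$ is zero.*

*Proof.* (a) Let $H\subset K=K_U$ be the closure of the image. The counit $p^*H^0p_*V\to V$ maps onto the largest constant sub-local system. Hence $V_u^H=V_u^K$ for every $V$.

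Fix $V$, and replace $\widetilde G,K,H$ by their images in $GL(V_u)$. Let $N$ be the kernel of the action of $\widetilde G$ on $\operatorname{gr}^WV_u$. It is normal and unipotent. By (P3), $HN/N$ is reductive, so $\widetilde G/HN$ is affine.

The map $\widetilde G/H\to\widetilde G/HN$ is a fibre bundle with affine fibre $N/(N\cap H)$. So $\widetilde G/H$ is affine. Since $\mathcal O(\widetilde G)^H=\mathcal O(\widetilde G)^K$, the map $\widetilde G/H\to\widetilde G/K$ of affine varieties is an isomorphism. Thus $H=K$.

(b) The map $\tau_{\le1}p_*V\to u^*V$ is injective on $H^0$. Its fibre is therefore $E[-1]$ for some $E\in\mathsf T$, and the resulting map $\alpha:E[-1]\to p_*V$ is surjective on $H^1$.

Let $V'$ be the cone of the adjoint map $p^*E[-1]\to V$. It is an extension of $p^*E$ by $V$, and lies in $\mathsf M(U)$ by (P2). By adjunction, the composite of $\alpha$ with $p_*V\to p_*V'$ is zero. ∎

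### 2.3. Arbitrary varieties

An *elementary fibration* is the complement of a finite étale divisor of positive degree in a smooth projective family of connected curves. Call a variety *good* if it is a point or an elementary fibration over a good variety. Good varieties are smooth, connected and affine. Every point of a smooth variety has a good open neighbourhood [SGA4, XI, 3.3].

A *$\Theta$-local system* on $X$ is a local system with an algebraic action of $\Theta$ on the stalk at each point. No compatibility between these actions is required.

By Lemma 1(a), $\mathsf M(U)$ is a full subcategory of the $\Theta$-local systems on $U$, closed under subobjects. Moreover, a map of local systems between two of its objects is a morphism as soon as it is $\Theta$-equivariant at one point.

**Definition.** For any variety $X$, let $\mathsf M(X)$ consist of the $\Theta$-local systems of finite rank whose pull-back along every $U\to X$, with $U$ good, lies in $\mathsf M(U)$.

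These categories are stable under subquotients, sums, tensor products, duals and pull-backs.

For connected smooth quasi-projective $X$ this recovers the original category. Indeed, let $V$ satisfy the definition and let $U\subset X$ be a good open set. The intermediate extension $V'$ of $V|_U$ has underlying local system $|V|$, so it lies in the original category. On any good open set $U'$, the identification $|V|=|V'|$ is equivariant at the points of $U\cap U'$, hence everywhere.

**Lemma 2.** *Let $X$ be connected. Let $V$ be a $\Theta$-local system, of any rank, whose pull-back to each good $U\to X$ lies in $\operatorname{Ind}\mathsf M(U)$. Then the sub-local system generated by a $\Theta$-stable subspace $E\subset V_x$ is $\Theta$-stable at every point. In particular, if $|V|$ is a union of local systems of finite rank, then $V\in\operatorname{Ind}\mathsf M(X)$.*

*Proof.* If $X$ is good, the stalk at $x$ of the generated system is the span of $K_XE$. This is stable under $K_X\rtimes\Theta$, which proves the claim.

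In general, every path between points of $X$ is homotopic to a product of images of paths between points of good varieties. To see this, choose a proper surjection $X'\to X$ with $X'$ smooth. A semialgebraic representative of the path lifts piecewise to $X'$. Each break gives a complex point of $X'\times_XX'$, which can be moved along a path to an $F$-point. Now subdivide using a cover of $X'$ by good open sets.

The stalk at $y$ of the generated system is therefore a sum over chains of good varieties joining $x$ to $y$. Each summand is $\Theta$-stable, by repeated use of the good case. For the last assertion, take $E$ finite-dimensional. ∎

## 3. Cohomology of good varieties

**Proposition 3.** *If $U$ is good and $J$ is injective in $\operatorname{Ind}\mathsf M(U)$, then $H^i(U,|J|)=0$ for $i>0$.*

*Proof.* Cohomology of local systems on a variety commutes with filtered colimits. By Lemma 1(a), $K_U$-modules form a full subcategory of local systems.

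As a $K_U$-module, $\mathcal O(\widetilde G_U)$ is a sum of copies of $\mathcal O(K_U)$. Hence $J$ is $K_U$-injective, and the proposition is equivalent to the acyclicity of all injective $K_U$-modules.

A class in $H^1(U,|J|)$ comes from some $V\subset J$ of finite rank. The inclusion extends to the object $V'$ of Lemma 1(b), so the class vanishes. Thus $H^1(U,|J|)=0$.

We now argue by induction on dimension. Let $f:U\to B$ be an elementary fibration with $B$ good. It is a topological fibre bundle whose fibres are open curves. So $R^if_*|J|=0$ for $i\ge2$. By (P1) and (P2), $f_*|J|$ and $R^1f_*|J|$ are $K_B$-modules.

The functor $\operatorname{Hom}(-,f_*|J|)=\operatorname{Hom}(f^*-,|J|)$ is exact on $K_B$-modules. So $f_*|J|$ is injective, and hence acyclic by induction. The Leray spectral sequence gives

$$H^0(B,R^1f_*|J|)=H^1(U,|J|)=0.$$

This holds for every injective object, so we may apply it to $J\otimes f^*\mathcal O(\widetilde G_B)$. By the projection formula,

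$$\big(R^1f_*|J|\otimes\mathcal O(K_B)\big)^{K_B}=0.$$

But $(L\otimes\mathcal O(K_B))^{K_B}\cong L$ for every $K_B$-module $L$. Hence $R^1f_*|J|=0$, and $H^i(U,|J|)=H^i(B,f_*|J|)=0$ for $i>0$. ∎

## 4. Multiplicative cochains

Fix a small category of varieties containing every isomorphism class. Let $I=I(X)$ be the category of all morphisms $U\to X$ with $U$ good.

**Lemma 4.** *For a local system $\mathbb V$ on $X$, the map $R\Gamma(X,\mathbb V)\to R\lim_{U\in I}R\Gamma(U,\mathbb V)$ is an isomorphism.*

*Proof.* Give the varieties over $X$ the topology generated by open covers and proper surjections. Let $\Phi(Y)=S(Y,\mathbb V)$, and let $\mathcal I$ be an injective resolution of the sheafification of $\Phi$. Hypercovers in this topology satisfy cohomological descent [De, 5.3]. By Verdier's hypercovering theorem, $\Phi(Y)\to\mathcal I(Y)$ is a quasi-isomorphism for every $Y$.

By resolution of singularities, every $Y$ is covered by good varieties. So restriction to $I$ is an equivalence of sheaf categories [SGA4, III, 4.1]. Thus $\mathcal I|_I$ consists of injective sheaves, hence of injective presheaves, and $\lim_I\mathcal I=\mathcal I(X)$. Therefore $R\lim_I\Phi\simeq\mathcal I(X)\simeq\Phi(X)$. ∎

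The functor $\omega$ does not in general commute with infinite limits in $\operatorname{Ind}\mathsf T$. The next lemma deals with this.

**Lemma 5.** *Let $N$ be a complex, in degrees $\ge0$, of injective objects of $\operatorname{Fun}(I^{op},\operatorname{Ind}\mathsf T)$. Suppose that all $H^b(N(U))$ and all $H^b(R\lim\omega N)$ are finite-dimensional. Then $\omega\lim N\to R\lim\omega N$ is a quasi-isomorphism.*

*Proof.* For a simplicial subset $L$ of the nerve of $I$, let $N_L$ be the total complex of

$$\prod_{(U_0\to\dots\to U_a)\in L}N^b(U_0).$$

Let $L$ run over the directed set of finite simplicial subsets. Then $\lim_LN_L$ is the complex attached to the whole nerve.

The map $\lim N\to\lim_LN_L$ is a quasi-isomorphism. Indeed, it becomes one after applying $\operatorname{Hom}(H,-)$ for any $H\in\operatorname{Ind}\mathsf T$, since each $\operatorname{Hom}(H,N^b)$ is an injective diagram of vector spaces.

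For finite $L$, the complex $N_L$ has finite-dimensional cohomology, and its formation commutes with $\omega$. Each term of the inverse system $(N_L)_L$ is injective. It is a product, over simplices $\sigma$, of systems equal to a fixed injective object when $\sigma\in L$ and to zero otherwise. The same holds for $(\omega N_L)_L$. We obtain spectral sequences

$$R^a\lim\nolimits_L H^b(N_L)\Rightarrow H^{a+b}(\lim N),\qquad R^a\lim\nolimits_L\omega H^b(N_L)\Rightarrow H^{a+b}(R\lim\omega N).$$

Directed inverse systems of finite-dimensional vector spaces have no higher limits. So $\lim_L\omega H^b(N_L)=H^b(R\lim\omega N)$, which is finite-dimensional.

Since $\omega$ commutes with colimits, $\operatorname{colim}_LH^b(N_L)^*$ is a finite-dimensional object of $\operatorname{Ind}\mathsf T$. Let $E^b$ be its dual, so that $\omega E^b=H^b(R\lim\omega N)$. By finite-dimensionality, the kernels and cokernels of the maps $E^b\to H^b(N_L)$ form pro-zero systems.

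For vector spaces, all $R^a\lim$ vanish on pro-zero directed systems, and constant directed systems are acyclic. The same holds in $\operatorname{Ind}\mathsf T$. To see this, resolve a system $E$ by the systems $(\omega_*\omega)^{n+1}E$, where $\omega_*=-\otimes\mathcal O(\Theta)$. The functor $\omega_*$ is exact and right adjoint to the exact functor $\omega$, so it commutes with every $R^a\lim$.

The first spectral sequence therefore gives $H^b(\lim N)=E^b$, compatibly with the second. ∎

Let $\mathsf A(X)$ be the abelian tensor category of systems $(M_U)_{U\in I}$, where $M_U\in\operatorname{Ind}\mathsf M(U)$, with transitive maps $f^*M_U\to M_{U'}$ for $f:U'\to U$. These maps need not be isomorphisms. Define $\mathsf A'(X)$ in the same way, using all sheaves of $k$-vector spaces on the $U(\mathbb C)$. Realization and pull-back give exact tensor functors

$$\mathsf A(X)\longrightarrow\mathsf A'(X)\longleftarrow\operatorname{Sh}(X(\mathbb C)).\tag{2}$$

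Let $\phi^*$ send an object of $\mathsf A(X)$ to its family of stalks, indexed by all pairs $(U,u)$ with $u\in U(\mathbb C)$. This is an exact conservative tensor functor to families of vector spaces. Its right adjoint is

$$(\phi_*E)_U=\prod_{(U',u'),\ f:U'\to U}c_{U,f(u')}(E_{U',u'}).$$

Here $c_{U,u}$ is right adjoint to the stalk functor at $u$, and the product is taken in $\operatorname{Ind}\mathsf M(U)$. Both $\phi_*E$ and its components $(\phi_*E)_U$ are injective.

Let $h_U:\operatorname{Ind}\mathsf M(U)\to\operatorname{Ind}\mathsf T$ be the functor of $K_U$-invariants, which is right adjoint to $p^*$. For $V\in\mathsf M(X)$ put

$$J(V)=(\phi_*\phi^*)^{\bullet+1}V,\qquad C(X,V)=\lim_{U\in I}h_U\big(J(V)_U\big).$$

The cosimplicial object $J(V)$ is a resolution of $V$, because it becomes a split resolution after applying $\phi^*$.

The same construction in $\mathsf A'(X)$ gives a resolution $J'$ and cochains $C'=\lim_U\Gamma(U,J'_U)$. In $\operatorname{Sh}(X(\mathbb C))$ it gives the Godement resolution $J''$ and the cochains $S$.

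The functors (2) commute with stalks. They therefore induce maps of resolutions $|J|\to J'\leftarrow J''$ in $\mathsf A'(X)$, and maps

$$\omega C(X,V)\longrightarrow C'(X,|V|)\longleftarrow S(X,|V|).\tag{3}$$

**Theorem 6.** *The functor $C(X,-)$, from $\mathsf M(X)$ to cosimplicial objects of $\operatorname{Ind}\mathsf T$, is lax symmetric monoidal and contravariant in $X$. Both $J$ and $C$ are exact and commute with tensoring by objects of $\mathsf T$. The maps (3) are natural monoidal quasi-isomorphisms.*

*Proof.* The functors $\phi_*$ and $\lim_Uh_U$ are right adjoint to tensor functors. So they are lax symmetric monoidal, the units and counits are monoidal, and the projection formula holds for dualizable objects. The comparison maps are built from units and counits, and so are monoidal.

A morphism $Y\to X$ gives a restriction functor $\mathsf A(X)\to\mathsf A(Y)$ that commutes with stalks. This gives functoriality in $X$. Exactness holds because short exact sequences split after applying $\phi^*$.

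Put $N(U)=h_U(J(V)_U)$ and $N'(U)=\Gamma(U,J'_U)$. These are complexes of injective diagrams, since right adjoints of exact functors preserve injectives. So the right-hand map in (3) is the map of Lemma 4.

By Lemma 1(a), $\omega N(U)=\Gamma(U,|J(V)_U|)$. By Proposition 3, $|J(V)_U|$ is an acyclic resolution of $|V|$ on $U$. Hence $\omega N(U)\to N'(U)$ is a quasi-isomorphism.

It follows that $\omega H^b(N(U))=H^b(U,|V|)$ and $H^b(R\lim\omega N)=H^b(X,|V|)$. These are finite-dimensional. Lemma 5 now shows that the left-hand map in (3) is a quasi-isomorphism. ∎

We define $H^n(X,V)=H^nC(X,V)\in\mathsf T$.

## 5. Proof of Theorem A

**Step 1: matrix coefficients.** Let $\Pi(x,y)$ be the set of homotopy classes of paths from $x$ to $y$. For $V\in\mathsf M(X)$ define

$$c_V:V_x\otimes V_y^*\to\operatorname{Fun}(\Pi(x,y),k),\qquad c_V(v\otimes\lambda)(\gamma)=\lambda(\gamma v).$$

Its kernel is the annihilator of the span $E_{x,y}\subset\operatorname{Hom}(V_x,V_y)$ of the parallel transports. Apply Lemma 2 to the line spanned by the identity in the stalk at $x$ of $\operatorname{Hom}(V_x,V)$. It shows that $E_{x,y}$ is $\Theta$-stable.

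So the union $\mathcal F_{x,y}$ of the images of all the $c_V$ has a unique $\Theta$-action for which they are equivariant. Compatibility for different $V$ follows by taking direct sums.

The family $\mathcal F$ is a union of quotients of the objects $V\boxtimes V^*$, so it lies in $\operatorname{Ind}\mathsf M(X\times X)$. Its product, coproduct, counit and antipode are induced by tensor product, coevaluation, evaluation and duality. Hence they are morphisms. So is pull-back along a map of varieties.

The matrix coefficients of the semisimplification of $|V|$ are the functionals on $E_{x,y}$ that vanish on

$$\{a\in E_{x,y}:\operatorname{tr}(ba)=0\text{ for all }b\in E_{y,x}\}.$$

This is because, in characteristic zero, the radical of the matrix algebra $E_{x,x}$ is the kernel of its trace form. The displayed subspace is $\Theta$-stable.

Apply this to tensor products of members of $\mathfrak V$ and their duals. Semisimplification commutes with $\otimes$ by Chevalley's theorem, so $\mathcal O(R_{x,y})\subset\mathcal F_{x,y}$ is $\Theta$-stable. Thus $\mathcal O(R_x)$ is a Hopf algebra in $\operatorname{Ind}\mathsf T$, and it coacts on the commutative algebra $\mathcal P^x\in\operatorname{Ind}\mathsf M(X)$.

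**Step 2: the model.** Put $R=R_x$, $J=J(\mathcal P^x)$ and $C=C(X,\mathcal P^x)$. By Theorem 6, these are cosimplicial commutative algebras with a coaction of $\mathcal O(R)$.

The point $x$ is an object of $I$. So there are maps $C\to J_x\leftarrow\mathcal O(R)$, and the second is a quasi-isomorphism. Define

$$A_x=C\times_{J_x}J_x^{\Delta^1}\times_{J_x}\mathcal O(R),\qquad (J_x^{\Delta^1})^n=\prod_{\Delta^1_n}J_x^n.$$

Only finite limits occur, so this construction commutes with $\omega$. The arrow $A_x\to J_x^{\Delta^1}\times_{J_x}\mathcal O(R)$ maps by quasi-isomorphisms to both of the arrows $C\to J_x$ and $A_x\to\mathcal O(R)$.

Applying the same replacement to the other two terms of (3) identifies $\omega A_x$ with $S_x$, up to augmented equivariant quasi-isomorphism. Every step is functorial. This proves part 1.

**Step 3: moving the base point.** The counit $p^*C\to J$ is a map of algebras in $\mathsf A(X)$. Form the bar and Hochschild complexes in $\mathsf A(X)$, using direct sum totalization:

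$$\mathcal B=B(J_x,C,J)^R,\qquad\mathcal E=(C^{\otimes\bullet}\otimes J)^R.$$

Consider the twisting functor $\tau(M)=(M\otimes\mathcal O(R_{x,y}))^R$. It is a tensor equivalence from $R_x$-modules to $R_y$-modules. It preserves invariants and sends $\mathcal P^x$ to $\mathcal P^y$. By Step 1 it is defined within $\operatorname{Ind}\mathsf T$, and by Theorem 6 it commutes with $J$ and $C$. Hence $\mathcal E$ is canonically independent of $x$.

Form the same two complexes from $(C',J')$ and from $(S,J'')$. Bar and Hochschild complexes preserve quasi-isomorphisms, as one sees by filtering by the number of factors. Taking $R$-invariants is exact.

So the realizations of $H^i(\mathcal B)$ and $H^i(\mathcal E)$ are pulled back from the local systems on $X$ with stalks

$$H^iB\big(\mathcal O(R),S_x,\mathcal O(R_{x,y})\big)^R=H^iB\big(k,S_x,\mathcal O(R_{x,y})\big),$$

$$H^i\big(S_x^{\otimes\bullet}\otimes\mathcal O(R_{x,y})\big)^R=H^iB(k,S_y,k).$$

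The second equality uses $\tau(S_x)=S_y$.

In particular, the transition maps of $H^i(\mathcal B)$ and $H^i(\mathcal E)$ are isomorphisms. Their components at the points $y\in I$ therefore make these local systems into $\Theta$-local systems satisfying the hypothesis of Lemma 2.

By Step 2, the stalks at $x$ carry the structures of $H^iB(k,A_x,\mathcal O(R))$ and $H^iB(k,A_x,k)$. Since $\mathcal E$ is independent of $x$, the stalk of $H^i(\mathcal E)$ at any $y$ is $H^iB(k,A_y,k)$.

**Step 4: the fundamental groupoid.** By (1), Step 3 and Lemma 2, the family $y\mapsto\mathcal O(\mathcal G_{x,y})$ is an object of $\operatorname{Ind}\mathsf M(X)$. Its counit $\varepsilon$ at $x$ is a morphism, being induced by the augmentation of $A_x$.

Let $V$ be any structure on this local system with these two properties. For $f\in V_y$ and $\gamma\in\Pi(x,y)$ we have $f(\gamma)=\varepsilon(\gamma^{-1}f)$. Thus $f$ is the antipode of $c_V(f\otimes\varepsilon)\in\mathcal F_{y,x}$.

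It follows that $V_y$ is a $\Theta$-submodule of $\mathcal F_{x,y}$. This proves uniqueness. Together with Step 1, it proves part 2.

For part 3, the coaction on $V_x$ is a morphism because $c_V$ is. A map of local systems that is equivariant at $x$ is equivariant everywhere, by Lemma 2 applied to its graph. So the functor is fully faithful.

A comodule $H$ in $\mathsf T$ embeds, by $h\mapsto(g\mapsto g^{-1}h)$, in the stalk at $x$ of $H\otimes\mathcal O(\mathcal G_{x,-})$. The embedding is equivariant for monodromy and for $\Theta$. By Lemma 2, its image is the stalk of a subobject. So the functor is essentially surjective.

**Step 5: higher homotopy groups.** The Hopf algebra operations on $H^*B(k,A_y,k)$ are given by universal formulas in the structure maps of $A_y$, so they are morphisms. The same holds for the map $H^n(A_y)\to H^{n-1}B(k,A_y,k)$, $a\mapsto[a]$.

On indecomposables, the cobracket is dual to the Whitehead product, and this last map is dual to the Hurewicz map. By (1), Step 3 and Lemma 2, the indecomposables of degree $n-1$ form an object of $\operatorname{Ind}\mathsf M(X)$. The group $\mathcal G_y$ acts by monodromy, so its coaction is a morphism by part 3. This proves part 4.

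**Step 6: semisimple local systems.** Let $\mathbb V$ be semisimple on a normal variety $X$. Choose a proper birational map $X'\to X$ with $X'$ smooth and quasi-projective. It is surjective on fundamental groups, so $\mathbb V$ is semisimple on $X'$.

Given a good $U\to X$, choose a dominant generically finite map $U'\to U$, with $U'$ smooth, connected and quasi-projective, such that $U'\to X$ lifts to $X'$. By (P5) and (P3), $\mathbb V$ is semisimple on $U'$. The image of $\pi_1(U')$ has finite index in $\pi_1(U)$, so $\mathbb V$ is semisimple on $U$.

By (P5), $\mathbb V$ with the trivial $\Theta$-action on its stalks lies in $\mathsf M(X)$. This proves part 5. ∎

## 6. Weights

**Proposition 7.** *If $X$ is smooth and quasi-projective, then $H^n(X,V)\cong H^np_*V$ in $\mathsf T$.*

*Proof.* We may assume $X$ is connected, of dimension $d$. Choose a Zariski hypercover $j_\bullet:U_\bullet\to X$ whose terms are finite disjoint unions of good open sets. Each $j_a$ is affine and étale, so $j_{a*}$ is exact on $\mathsf P$.

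The total complex $Q$ of the double complex $j_{a*}J^b(V)_{U_a}$ is then a resolution of $V$ in $\operatorname{Ind}\mathsf P(X)[-d]$. This is checked on perverse sheaves, where it is Zariski descent.

The functors $H^np_*$ extend by colimits to a $\delta$-functor on this category, vanishing for $n<0$. By Proposition 3, the terms of $Q$ are acyclic for it. So $H^np_*V$ is the cohomology of

$$H^0p_*Q=\operatorname{Tot}\,h_{U_a}\big(J^b(V)_{U_a}\big).$$

The natural map from $C(X,V)$ to this complex is a quasi-isomorphism, by Theorem 6 and descent. ∎

For the rest of this section we work in (H) or (T).

**Lemma 8.** *Let $j:X\to\overline X$ be the complement of a simple normal crossings divisor in a smooth projective variety. Let $V\in\mathsf M(X)$ be pure of weight $0$. For every point $i:\{x\}\to\overline X$, the object $H^b(i^*j_*V)$ has weights $\le2b+m(V)$.*

*Proof.* Put $m=m(V)$. The case $x\in X$ is trivial. Otherwise, shrink $\overline X$ so that it has étale coordinates $z_1,\dots,z_d$ vanishing at $x$, with boundary $z_1\cdots z_r=0$.

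On $\mathbb G_m$, Lemma 1(b) gives the Kummer extension $0\to\mathbf 1\to\mathcal K\to\mathbf 1(-1)\to0$. Here $\mathbf 1(-1)=H^1(\mathbb G_m)$ has weight $2$. The algebra $\mathcal L=\operatorname{colim}\operatorname{Sym}^n\mathcal K$ has stalk $k[t]$, with monodromy $t\mapsto t+1$. Differentiation gives an exact sequence

$$0\to\mathbf 1\to\mathcal L\to\mathcal L(-1)\to0.\tag{4}$$

Put $\mathcal L_r=\bigotimes_{l\le r}z_l^*\mathcal L$ and $\Psi=H^0(i^*j_*(V\otimes\mathcal L_r))$.

The group $H^b(\mathbb Z^r,|V|\otimes k[t_1,\dots,t_r])$ vanishes for $b>0$. For $b=0$, evaluation at $t=0$ identifies it with the largest subspace on which the $r$ local monodromies are unipotent.

Tensoring together the $r$ resolutions (4) therefore shows that $H^b(i^*j_*V)$ is a subquotient of $\Psi(-b)^{\oplus\binom rb}$. It remains to show that $\Psi$ has weights $\le m$.

Let $Z$ be the punctured curve through $x$ given by $z_1=\dots=z_r$ and $z_{r+1}=\dots=z_d=0$. Restriction to $Z$ and the product $\mathcal L^{\otimes r}\to\mathcal L$ give a morphism $\Psi\to\Psi_Z$. It is injective, by the description of the underlying spaces above.

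By (4) and (P4), the cokernel of $\Psi_Z\to\Psi_Z(-1)$ has weights $\le m+2$. If $w$ is the largest weight of $\Psi_Z$, then the weight $w+2$ occurs in this cokernel. Hence $w\le m$. ∎

**Proof of Theorem B.** (1) First let $X$ be smooth and quasi-projective. By Proposition 7 and (P3), $H^n(X,V)$ has weights $\ge n$. It is pure of weight $n$ if $X$ is projective.

Choose $\overline X$ as in Lemma 8, with its usual stratification. On each stratum $Z$, the cohomology objects $L_Z^b$ of $(j_*V)|_Z$ lie in $\mathsf M(Z)$. By Lemma 8, they have weights $\le2b+m(V)$.

By the localization triangles, $H^n(X,V)$ is an iterated extension of subquotients of the objects $H^ap_!L_Z^b$, with $a+b=n$ and $a,b\ge0$. By (P3), these have weights at most $a+2b+m(V)\le2n+m(V)$.

For general $X$, choose a proper hypercover $X_\bullet\to X$ by smooth quasi-projective varieties, projective if $X$ is proper. By Theorem 6 and descent, $C(X,V)\to\operatorname{Tot}C(X_\bullet,V)$ is a quasi-isomorphism. This gives a spectral sequence $H^b(X_a,V)\Rightarrow H^{a+b}(X,V)$ in $\mathsf T$. Pull-back does not increase $m(V)$, so both upper bounds follow.

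Finally, let $X'\to X$ be proper and birational, with $X'$ smooth and quasi-projective. The map $H^n(X,V)\to H^n(X',V)$ is injective if $X$ is smooth, by Poincaré duality. It is also injective if $X$ is normal and $n=1$, by surjectivity on $\pi_1$. This gives the lower bounds.

(2) By Step 1, $\mathcal P^x$ is pure of weight $0$. Also $H^0(A_x)=k$.

The bar filtration of $\mathcal O(\mathcal G_x)$ begins with $\mathcal O(R_x)$. Its later graded pieces are subquotients of $H^1(A_x)^{\otimes s}\otimes\mathcal O(R_x)$ with $s\ge1$. For normal $X$ these have positive weights.

For $n\ge2$, the graded pieces of $H^{n-1}B(k,A_x,k)$ are subquotients of sums of $H^{a_1}(A_x)\otimes\dots\otimes H^{a_s}(A_x)$, with $s\ge1$ and $\sum a_i=n-1+s$. For smooth $X$ these have weights $\ge n$. ∎

**Sharpness.** In (T), the weight $2n+m$ occurs for all $n\ge1$ and $m\ge0$. Let $Y$ be the open modular curve of level $3$, which has four cusps. Let $V$ be the $m$-th symmetric power of the standard local system, so that $m(V)=m$.

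By (P4), each cusp contributes a local $H^1$ of rank one and weight $m+2$. Since $\dim H^2_c(Y,V)\le1$, this weight occurs in $H^1(Y,V)$. By the Künneth formula, the weight $2n+m$ occurs in $H^n(Y\times\mathbb G_m^{n-1},V)$.

## 7. Proof of Corollary C

Work in (T). Let $\mathfrak V$ consist of the local systems attached to the representations of $R$, with trivial $\Theta$-action on the stalks. This is allowed by Theorem A(5). Then $\Theta$ acts trivially on $R$.

Choose a cocharacter $\mathbb G_m\to\Theta$ that splits the weight filtration [Z]. By Theorem B(2), $\mathcal O(\mathcal G_x)$ becomes a non-negatively graded Hopf algebra with degree zero part $\mathcal O(R)$. Projection to degree zero gives a splitting $R\to\mathcal G_x$ fixed by $\mathbb G_m$. So the reductive group $R\times\mathbb G_m$ acts on $\mathfrak u$.

**(1)** By Theorem A(3), the $H^i(X,-)$ form a $\delta$-functor from $\mathcal G_x\rtimes\Theta$-modules to $\operatorname{Ind}\mathsf T$. In degree zero it is the functor of $\mathcal G_x$-invariants. So there are $\Theta$-equivariant maps $H^i(\mathcal G_x,-)\to H^i(X,-)$.

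These maps are bijective for $i=1$, because $\mathcal G_x$-modules are closed under extensions of local systems. By dimension shifting, they are injective for $i=2$. For a representation $V$ of $R$ this gives graded maps

$$\operatorname{Hom}_R(H_1(\mathfrak u),V)\cong H^1(X,V),\qquad\operatorname{Hom}_R(H_2(\mathfrak u),V)\hookrightarrow H^2(X,V),\tag{5}$$

where homology and homomorphisms are continuous.

Choose an $R\times\mathbb G_m$-equivariant section of $\mathfrak u\to H_1(\mathfrak u)$. It presents $\mathfrak u$ as $\mathfrak f/\mathfrak r$, where $\mathfrak f$ is free pronilpotent on $H_1(\mathfrak u)$ and $\mathfrak r\subset[\mathfrak f,\mathfrak f]$. An equivariant section of $\mathfrak r\to\mathfrak r/[\mathfrak f,\mathfrak r]=H_2(\mathfrak u)$ gives generators of the closed ideal $\mathfrak r$.

Define degree on $\mathfrak f$ to be minus the weight. The bounds now follow from (5) and Theorem B(1). The relations have degree at least $2$ because they lie in $[\mathfrak f,\mathfrak f]$.

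**(2)** Let $\mathfrak m$ be the maximal ideal of an Artinian local $\mathbb C$-algebra with residue field $\mathbb C$. By the universal property of $\mathcal G_x$, deformations of $\rho$ over this algebra are the homomorphisms

$$\mathcal G_x\to R\ltimes\exp(\mathfrak g\otimes\mathfrak m)$$

over $R$.

Fix a linear complement $\mathfrak c$ to $\mathfrak g^R$ in $\mathfrak g$. By the conjugacy of Levi subgroups, the restriction of such a homomorphism to $R$ is conjugate to the standard inclusion by a unique element of $\exp(\mathfrak c\otimes\mathfrak m)$. Hence the deformation functor is

$$(\mathfrak c\otimes\mathfrak m)\times\operatorname{Hom}_{R,\mathrm{Lie}}(\mathfrak u,\mathfrak g\otimes\mathfrak m).$$

By the presentation in (1), the second factor is the zero locus of the formal map

$$\operatorname{Hom}_R(H_1(\mathfrak u),\mathfrak g)\to\operatorname{Hom}_R(H_2(\mathfrak u),\mathfrak g)$$

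that evaluates the relations. This map is $\mathbb G_m$-equivariant and has no constant or linear term.

By (5) and Theorem B(1), both spaces are finite-dimensional. The source has weights in $[1,m+2]$ and the target has weights $\le m+4$. So the components of the map are weighted homogeneous polynomials of the stated degrees. Give the coordinates on $\mathfrak c$ weight $1$.

For $G=GL_r$, an element acts on $\mathfrak g$ with Jordan blocks of size at most $2r-1$. So $m+4\le2r+2$.

**(3)** The normalized cochain algebra of $A_x$ is a differential graded algebra in the semisimple category of $R\times\mathbb G_m$-modules. Homotopy transfer in this category gives a minimal $A_\infty$-model whose operations preserve weight.

The operation $\mu_s$ has degree $2-s$. So an output of degree $n$ comes from inputs of total degree $n+s-2$. By Theorem B(1), their total weight is at least $n+s-2$. A nonzero component in $H^n(X,V)\otimes V_x^*$ therefore forces $n+s-2\le2n+m(V)$. ∎
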